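\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cZ{\mathcal Z}
\newcommand\sys{\operatorname{Sys}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Prob{\operatorname{Prob}}

\begin{document}

\title{Level sets of Lagrange values on every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

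\begin{abstract}
We study the Lagrange values of the directions on a single translation surface. For every surface and every large $L$, we show that the directions of value exactly $L$ have the same Hausdorff dimension as those of value at most $L$. This dimension depends only on $L$ and on the orbit closure of the surface. It is continuous in $L$ and tends to one. The main tool is a rigidity theorem for measures invariant under the Teichm\"uller flow whose dimension along horocycles is close to one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Lagrange value of an irrational number $\alpha$ is
$$L(\alpha)=\limsup_{p,q\to\infty}\frac1{q|q\alpha-p|}.$$
Hall \cite{hall} proved that every large real number is a Lagrange value. The size of the sets on which these values are taken was understood much later. Moreira \cite{moreira} showed that the Hausdorff dimension of $\{\alpha;\ L(\alpha)\le L\}$ is continuous in $L$. Moreira and Villamil \cite{mv} showed that, on Hall's ray, the level set $\{\alpha;\ L(\alpha)=L\}$ has this same dimension. We extend both statements, for large $L$, to all translation surfaces.

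\subsection{Lagrange values of a translation surface}

Surfaces have area one and may have marked points. The systole $\sys(X)$ is the length of a shortest saddle connection. In $G=\mathrm{SL}(2,\RR)$ set
$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
$$
The Lagrange value of the co-slope $\alpha$ on $X$ is
$$L_X(\alpha):=\limsup_{t\to+\infty}\frac{2}{\sys(g_tu_\alpha X)^2}.$$
By Vorobets' identity, this is the function introduced by Hubert, Marchese and Ulcigrai \cite{hmu}. They proved that it takes all large values when $X$ is square-tiled.

\begin{thm}\label{main}
Let $\cM$ be the closure of a $G$-orbit in a stratum. There exist $L_0>0$ and a continuous non-decreasing function $D_\cM:[L_0,+\infty)\to(0,1]$, tending to $1$ at infinity, with the following property. For every $X$ with $\overline{GX}=\cM$, every non-empty open interval $I$ and every $L\ge L_0$,
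$$
\dim_H\{\alpha\in I;\ L_X(\alpha)=L\}=\dim_H\{\alpha\in I;\ L_X(\alpha)\le L\}=D_\cM(L).
$$
\end{thm}

There is no exceptional set of surfaces, and no hypothesis on the rank or on the arithmetic of $\cM$. In particular the directions of any translation surface realize a Hall ray, each value on a set of the largest possible dimension. The theorem applies, for instance, to the unfolding of any rational polygon.

The function $D_\cM$ is given by the variational formula \eqref{defD}. Our constant $L_0$ is not effective. We do not prove that $D_\cM$ is strictly increasing, which is known for the torus \cite{mv}.

\subsection{Relations with other results in the literature}

Artigiani, Marchese and Ulcigrai \cite{amu} extended the Hall ray of \cite{hmu} to Veech surfaces. On an arbitrary surface, Chaika, Cheung and Masur \cite{ccm} proved that bounded directions are winning. Marchese, Trevi\~no and Weil \cite{mtw} gave upper and lower bounds for the dimension of $\{L_X\le L\}$. Their upper bound shows that $D_\cM<1$.

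For a Veech surface, the geodesics in question lie on one hyperbolic surface of finite area. In general they form a one-parameter family in $\cM$, and the set $\{L_X\le L\}$ is a slice of a fractal of higher dimension. We have to show that no slice through a surface with dense orbit is exceptional. This is done by Theorem \ref{rigidity}: a measure invariant under the Teichm\"uller flow, with dimension close to one along horocycles, cannot be concentrated on a null set of $G$-orbits unless it lives on a smaller locus.

The proof uses \cite{em,emm,efw} and borrows several ideas. We encode measures on directions by Furstenberg's CP-chains \cite{furstenberg,hs}. The comparison of stable and unstable entropy along a measurable subbundle is modelled on the last step of Eskin and Mirzakhani \cite{em}. Our lower bound for entropy is a form of the Loomis--Whitney inequality. The use of exponential separation of algebraic numbers comes from the theory of self-similar sets, as in \cite{hochman}. The closest earlier rigidity statement is Solan's gap for critical exponents of Veech groups \cite{solan}. It concerns the case of a single $G$-orbit, and \S\ref{arith} is an argument of the same kind.

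\subsection*{Structure of the paper}

In \S\ref{background} we collect background material. In \S\ref{chains} we introduce chains and prove their basic properties. In \S\ref{secrigidity} we prove the rigidity theorem, and in \S\ref{sechall} we deduce Theorem \ref{main}.

\section{Background}\label{background}

\subsection{Invariant loci}

We fix $\cM$, and all constants may depend on it. By \cite{em,emm}, $\cM$ is an immersed linear suborbifold carrying an ergodic $G$-invariant probability measure $\mu$. We replace $\cM$ by a finite cover of its normalization which is a connected manifold, and on which the singularities are labelled.

A \emph{sub-locus} is a proper closed $G$-invariant subset of $\cM$. There are countably many, and each is a finite union of immersed linear submanifolds of smaller dimension. A surface is \emph{generic} if it lies in no sub-locus, that is, if its orbit is dense. The measure $\mu$ is the only probability measure invariant under all $g_t$ and $u_s$ which gives zero mass to every sub-locus.

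\subsection{The cocycle}

Let $T\subset H^1(X,\Sigma;\RR)$ be the flat bundle whose complexification is tangent to the cone over $\cM$. Let $p$ be the projection to absolute cohomology and $\langle\cdot,\cdot\rangle$ the intersection form. The bundle $p(T)$ is symplectic, and half its dimension is the \emph{rank} of $\cM$. The bundle $R:=T\cap\ker p$ is trivial.

In period coordinates a surface is a pair $(x,y)\in T\times T$ with $\langle x,y\rangle=1$, and
$$g_t(x,y)=(e^tx,e^{-t}y),\qquad u_s(x,y)=(x-sy,y).$$
Set
$$\Pi:=\RR x+\RR y,\qquad T_0:=\{v\in T;\ \langle v,x\rangle=\langle v,y\rangle=0\}.$$
The splitting $T=\Pi\oplus T_0$ is preserved by parallel transport along $G$-orbits. We use the continuous norm of \cite{agy}, which transport along $g\in G$ changes by a factor at most $\|g\|$.

By Forni \cite{forni}, the logarithmic derivative of the Hodge norm on $p(T_0)$ along geodesics is bounded in absolute value by a continuous function $\lambda:\cM\to[0,1)$. Since $R$ is trivial, along a geodesic segment of length $t$ contained in a compact set, transport on $T_0$ and its inverse have norm at most
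\begin{equation}\label{forni}
C(1+t)\exp\Big(\int_0^t\lambda\Big)\le C'e^{(1-c)t}.
\end{equation}
The constants $C,C',c>0$ depend on the compact set.

The field of definition $\mathbf k$ of $T$ is a number field \cite{wright}. For an automorphism $\iota$ of $\overline\QQ$, let $T^\iota$ be the conjugate bundle. We call it \emph{proper} if $\iota$ is non-trivial on $\mathbf k$. We need two results on these bundles.
\begin{enumerate}
\item (Eskin, Filip and Wright \cite{efw}.) On $T_0$, and on every proper conjugate $T^\iota$, the algebraic hull of the $G$-action is the full group of automorphisms which are trivial on the kernel of $p$ and symplectic on its image. Recall that measurable $G$-invariant subbundles of tensor constructions are invariant under the hull.
\item (Filip \cite{filip}.) The bundles $p(T)$ and $p(T^\iota)$ have no zero Lyapunov exponent with respect to $\mu$.
\end{enumerate}

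\subsection{Dyadic intervals and recurrence}

Set $\tau:=\frac12\log2$. For a dyadic interval $J=[a,a+2^{-n}]\subset[0,1]$, of \emph{depth} $n$, put $Y_J:=g_{n\tau}u_aY$. We call $Y_J$ the \emph{end} of $J$, and a \emph{descendant} of $Y$. Subintervals of $J$ are identified with dyadic intervals for $Y_J$.

A \emph{path} from $Y$ is a number $s\in[0,1]$ with binary digits $j_0,j_1,\dots$. We write $J_n$ for its dyadic interval of depth $n$, and $Y_n:=Y_{J_n}$. Thus $Y_{n+1}=g_\tau u_{j_n/2}Y_n$. Let $\cP$ be the Markov operator obtained by choosing the digit uniformly.

Let $\cN$ be a sub-locus, possibly empty. By \cite[Proposition 2.13]{emm} there is a function $F=F_\cN\ge1$ with the following properties. It is bounded on compact subsets of $\cM\setminus\cN$, and its sublevel sets are relatively compact in $\cM\setminus\cN$. The function $\log F$ changes by a bounded amount under bounded elements of $G$. Finally, there is $b$ such that for every $\epsilon>0$ and all large $n$
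\begin{equation}\label{drift}
\cP^nF\le\epsilon F+b.
\end{equation}
The reference uses circle averages, and these dominate $\cP^nF$ up to a constant factor.

As in \cite{athreya}, the case $\cN=\emptyset$ gives a compact set $K_0$ and $c>0$ such that
\begin{equation}\label{athreya}
\mathrm{Leb}\{s;\ Y_k\notin K_0\text{ for at least half of the }k\le n\}\le CF_\emptyset(Y)e^{-cn}.
\end{equation}

\subsection{Spectral gap}

Fix a small compact symmetric neighborhood $\Theta$ of the identity in $G$, invariant under conjugation by rotations. Let $\chi$ be normalized Haar measure on $\Theta$. For a finite measure $\nu$ on $\cM$, let $|\nu|$ be its mass and let $\|\nu\|$ be the $L^2(\mu)$-norm of the density of $\chi*\nu$. This quantity is monotone in $\nu$. If $\nu$ is carried by $B$, then
\begin{equation}\label{cs}
|\nu|\le\|\nu\|\,\mu(\Theta B)^{1/2}.
\end{equation}

\begin{lem}\label{gap}
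There are constants $C_0,\beta,\kappa>0$ such that the following holds.
\begin{enumerate}
\item We have $\|\nu\cP^n\|\le\epsilon_n\|\nu\|+C_0|\nu|$, where $\epsilon_n\to0$.
\item If $\mu(\Theta B)<\beta$, then
$$\mu\{Z;\ g_{k\tau}Z\in B\text{ for at least half of the }k\le n\}\le Ce^{-\kappa n\tau}.$$
\item For every $\epsilon>0$ there is $t_1$ such that $g_{t_1}\Theta^2A$ meets $\Theta^2B$ whenever $\mu(\Theta A)\ge\epsilon$ and $\mu(\Theta B)\ge\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi'$ be normalized Haar measure on any compact neighborhood of the identity. By the spectral gap of Avila and Gou\"ezel \cite{ag}, the norm of $\chi'*g_t*\chi'$ on functions of mean zero tends to $0$ as $t\to\infty$. This gives (3).

Conjugation by $g_t$ keeps bounded sets of lower triangular matrices bounded for $t\ge0$. Hence, for a fixed $\chi'$,
$$\chi*(\nu\cP^n)\le C\,\chi'*g_{n\tau}*\chi'*\chi*\nu.$$
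This gives (1).

For (2), write $Z=u_sY$, where $Y$ has law $\mu$ and $s$ is uniform. If $g_{k\tau}Z\in B$, then $Y_k\in B':=u_{[-1,0]}B$, and $\mu(\Theta B')\le C\beta$. Fix $\delta>0$. By (1) and \eqref{cs}, if $n_1$ is large and $\beta$ is small, then $\cP^{n_1}$ multiplies $\|\nu\|$ by at most $C_0+1$ in general, and by at most $\delta$ if $\nu$ is carried by $B'$. So the probability of visiting $B'$ at half of $N$ successive times of a progression of step $n_1$ is at most $C2^N(C_0+1)^N\delta^{N/2}$. Take $\delta$ small and sum over the $n_1$ residue classes.
\end{proof}

\section{Chains}\label{chains}

\subsection{Definition}

\begin{defi}
A \emph{chain} is a stationary process $(Y_k,\sigma_k,j_k)_{k\in\ZZ}$, where $Y_k\in\cM$, $j_k\in\{0,1\}$ and $\sigma_k$ is a probability measure on binary sequences, satisfying two conditions. First, $Y_{k+1}=g_\tau u_{j_k/2}Y_k$. Second, $\sigma_k$ is the conditional law of $(j_k,j_{k+1},\dots)$ given the $\sigma$-algebra $\cG_k$ generated by the $(Y_i,\sigma_i,j_{i-1})$ with $i\le k$. The \emph{dimension} of the chain is $\mathbb E[-\log_2\sigma_0(j_0)]$.
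\end{defi}

Let $s_k\in[0,1]$ have digits $j_k,j_{k+1},\dots$, and put $Z_k:=u_{s_k}Y_k$. Then $Z_{k+1}=g_\tau Z_k$. The chain is \emph{generic} if $Y_0$ is almost surely generic. It has \emph{level at least $r$} if $\sys(g_tZ_0)\ge r$ for all $t$, and it is \emph{bounded} if this holds for some $r>0$.

We use the following standard facts on CP-chains \cite{furstenberg,hs}. Weak limits and ergodic components of chains are chains. In an ergodic chain, $-\frac1n\log_2\sigma_0(J_n)$ tends almost surely to the dimension.

Now let $\sigma$ be a probability measure on paths from a given surface, each of which stays in a compact set. Let $\sigma_k$ be its conditional measures. Along $\sigma$-almost every path, every weak limit of the empirical distributions of $(Y_k,\sigma_k,j_k)$ is a chain. Its dimension is the limit of $-\frac1n\log_2\sigma(J_n)$ along the same subsequence. This follows from the law of large numbers for martingale differences.

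\begin{lem}\label{tight}
For every sub-locus $\cN$, possibly empty, there is $C$ such that every generic chain of dimension at least $1-\eta$ satisfies, for all $A\ge1$,
$$\Prob(F_\cN(Y_0)>A)\le C(A^{-1}+\sqrt\eta).$$
\end{lem}

\begin{proof}
Fix $n$ such that \eqref{drift} holds with $\epsilon=1/2$, and set $\phi=\log(A+F_\cN)$. The increment $\phi(Y_n)-\phi(Y_0)$ is bounded independently of $A$. It has mean zero by stationarity. By Pinsker's inequality, replacing the $n$ digits by uniform ones changes this mean by at most $C\sqrt\eta$. With uniform digits, Jensen's inequality bounds the conditional mean by $b/A-\frac14\mathbf 1_{F_\cN(Y_0)>A}$.
\end{proof}

\subsection{Repulsion from sub-loci}

We need a criterion for a limit chain to be generic. Let $\sigma$ be a probability measure on paths from a generic surface. Assume that almost every path eventually stays in a compact set $K'$.

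Given a sub-locus $\cN$ and constants $\eta_1,C_1,\rho_0>0$, call a time $n$ \emph{regular} if there is $n'\le n$ such that
\begin{itemize}
\item either $n'=0$ or $\dist(Y_{n'},\cN)\ge\rho_0$;
\item $\sigma(J_n)\le C_1\,2^{-(1-\eta_1)(n-k)}\sigma(J_k)$ for all $n'\le k\le n$.
\end{itemize}

\begin{lem}\label{repel}
There is $\eta_1>0$, depending only on $\cM$, such that almost surely the regular times $n$ with $\dist(Y_n,\cN)<\rho$ have upper density at most $\psi(\rho)$. Here $\psi(\rho)\to0$ as $\rho\to0$, and $\psi$ depends only on $\cN,K',C_1,\rho_0$.
\end{lem}

\begin{proof}
Near a point of $K'$, the set $\cN$ is a union of boundedly many sheets $W\times W$ with $W\subset T$. The distance from $(x,y)$ to such a sheet is comparable to the norm of its class $(\bar x,\bar y)\in(T/W)^2$. Fix a small $\rho_1\le\rho_0$. A sheet can be continued along a path, in both directions, as long as the path stays in $K'$ and within $C\rho_1$ of it.

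Suppose that $Y$ is at distance between $\rho_1$ and $C\rho_1$ from a sheet. Consider the intervals of depth $\ell$ along which the subsequent points stay in $K'$ and within $\rho_1$ of the sheet. We claim that their proportion is at most $C2^{-2\eta_1\ell}$, with $\eta_1$ depending only on $\cM$.

By \eqref{athreya}, we may discard the paths spending half of their time outside $K_0$. The space $W$ contains the plane $\Pi$ of nearby points of the sheet. So Forni's estimate applies to $T/W$ at each step, with an error tending to $0$ with $\rho_1$. On the remaining paths, the inverse of the transport on $T/W$ therefore has norm at most $Ce^{(1-c_1)t}$, where $t=\ell\tau$ and $c_1>0$ depends only on $K_0$. The first normal coordinate at time $t$ is the transport of $e^t(\bar x-s\bar y)$. Hence $\|\bar x-s\bar y\|\le Ce^{-c_1t}$, and $s$ is confined to an interval of length $Ce^{-c_1t}$. This proves the claim.

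Let $E_{k,\ell}$ be the event that this situation occurs between the times $k$ and $k+\ell$, and that $\sigma(J_{k+\ell})\le C_12^{-(1-\eta_1)\ell}\sigma(J_k)$. It depends on the first $k+\ell$ digits. Its conditional probability given the first $k$ digits is at most $C2^{-\eta_1\ell}$.

Let $n$ be regular with $\dist(Y_n,\cN)<\rho$, and follow the nearest sheet backwards. Almost surely, only finitely many such $n$ allow us to follow it back to a given time at distance less than $\rho_1$. This follows from the same estimate and the Borel--Cantelli lemma, since the surface at that time is not in $\cN$. For the other $n$, the event $E_{n-\ell,\ell}$ holds for some $\ell\ge\ell_0:=c\log(\rho_1/\rho)$.

The average of $\mathbf 1_{E_{k,\ell}}$ over $k\le N$ differs from the average of its conditional expectations by at most $C(\ell/N)^{1/2}2^{-\eta_1\ell/2}$ in $L^2$. This is summable over $\ell$ and over $N=2^i$. So the upper density in question is at most $C\sum_{\ell\ge\ell_0}2^{-\eta_1\ell}$.
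\end{proof}

Consider now a sequence, possibly constant, of measures $\sigma^i$ as above, with a common set $K'$. Suppose that some times are \emph{marked} along each path, and record the marks as an extra coordinate. Take a limit of empirical distributions along a $\sigma^i$-typical path, then a weak limit in $i$, then an ergodic component. We call the result a \emph{limit chain}.

\begin{cor}\label{extract}
Assume that for some $\theta>0$ and $d$, and for every $i$, the following holds.
\begin{enumerate}
\item With positive probability, the marked times have upper density at least $\theta$.
\item For each $\cN$, the marked times outside a set of density zero are regular, with $C_1$ and $\rho_0$ independent of $i$.
\item For each $\ell$, we have $\sigma^i(J_{k+\ell})\le2^{-d\ell}\sigma^i(J_k)$ whenever $k$ and $k+\ell$ are marked, except for a set of $k$ of density zero.
\end{enumerate}
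Then there is a generic limit chain of dimension at least $d$ in which marks have positive probability.
\end{cor}

\begin{proof}
Choose the limits so that time $0$ is marked with probability at least $\theta$. By Lemma \ref{repel}, the probability that it is marked and $Y_0\in\cN$ is zero, for every $\cN$. So almost every ergodic component containing marks is generic. The inequality in (3) passes to the limit and bounds the dimension of such a component from below.
\end{proof}

\subsection{Growth of adapted subspaces}

Fix an ergodic chain and one of our bundles. A field of subspaces of the fiber over $Y_0$ is \emph{adapted} if it is $\cG_0$-measurable and equivariant under transport from $Y_k$ to $Y_{k+1}$. Its \emph{growth} is the exponential rate of its volume per unit of flow time. By Poincar\'e recurrence, the growth is zero if there is an equivariant measurable volume element.

\begin{lem}\label{growth}
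There is $\eta_2>0$ such that, for every ergodic generic chain of dimension at least $1-\eta_2$, the following adapted fields have growth greater than $\eta_2$.
\begin{enumerate}
\item Proper non-zero subspaces of $H\otimes\CC$, where $H=p(T_0)$, or $H=p(T^\iota)$ for a proper conjugate.
\item Lines in $E^*\otimes\CC$, where $E$ is a proper conjugate $T^\iota$, or $E=T_0$ and the rank is at least two.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there are chains with dimensions tending to $1$, and fields of a fixed type whose growths have upper limit at most $0$. View these fields as lines in a bundle $\mathcal V$, which is the complexification of $\bigwedge^kH$ or of $E^*$.

By Lemma \ref{tight}, their laws have a limit probability measure $\nu$ on $\PP(\mathcal V)$, giving zero mass to the fibers over sub-loci. By adaptedness and Pinsker's inequality, $\nu\cP=\nu$. The measure $\nu'=\int_0^1u_s\nu\,ds$ is then $g_\tau$-invariant. It equals $\int_0^1u_{2^ns}g_{n\tau}\nu\,ds$ for every $n$, so it is also $u_s$-invariant. Thus $\bar\nu=\frac1\tau\int_0^\tau g_t\nu'\,dt$ is invariant under all $g_t$ and $u_s$, and it projects to $\mu$. Its mean growth is non-positive, because the logarithmic cocycle is bounded and continuous.

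Let $\mathcal V_0(Y)$ be the space of vectors whose growth is non-positive along almost every geodesic ray of the Teichm\"uller disc issued from $Y$. Rays from different base points are asymptotic, so $\mathcal V_0$ is a measurable $G$-invariant subbundle. Its top exponent is non-positive. The set of lines of non-positive growth has positive $\bar\nu$-measure and is $g_t$-invariant. By the Mautner phenomenon it is $u_s$-invariant. Hence $\PP(\mathcal V_0)$ has positive $\bar\nu$-measure.

By \cite{efw}, $\mathcal V_0$ is invariant under the hull. In case (1), every non-trivial irreducible summand of $\bigwedge^kH$ has positive top exponent by \cite{filip}. So $\mathcal V_0$ is spanned by a power of the symplectic form. This vector is not decomposable, whereas $\bar\nu$ is carried by decomposable vectors. In case (2), every non-zero invariant subspace of $E^*$ contains $p(E)^*$, which has positive top exponent. Both cases are contradictory.
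\end{proof}

\section{Rigidity of chains of large dimension}\label{secrigidity}

\begin{thm}\label{rigidity}
There is $\eta_3>0$ such that the following holds for every bounded, ergodic, generic chain of dimension at least $1-\eta_3$. If $B$ is compact and $\Prob(Z_0\in B)>3/4$, then $\mu(\Theta B)\ge\beta$. Consequently, if $B$ is compact and $\mu(\Theta B)=0$, then $\Prob(Y_0\in B)=0$.
\end{thm}

The second assertion follows from the first by ergodicity, since $GB$ is then an invariant null set. In the rest of this section we fix such a chain, of dimension at least $1-\eta$, where $\eta$ is small in terms of $\cM$ alone. Other constants may depend on the chain. We write $\omega$ for a sample and $f$ for the shift. We always put $t=n\tau$, so that $2^{-n}=e^{-2t}$.

\subsection{Words and Bowen sets}

Choose a finite partition $\cQ$ of a neighborhood of the support of $Z_0$ into small pieces with null boundary, each contained in a period chart. Let $\cQ_a^b$ be the word formed by the pieces containing $Z_a,\dots,Z_b$. Let $\cF$ be the $\sigma$-algebra generated by the \emph{future} $\cQ_0^\infty$.

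Let $h$ be the entropy of this process per unit of flow time. Almost surely, the probabilities of $\cQ_0^n$ and $\cQ_{-n}^0$, and the conditional probability of $\cQ_{-n}^0$ given $\cF$, are all $e^{-ht+o(t)}$. By Egorov's theorem, we fix an event $\Gamma$ of probability close to one on which all the almost sure limits used below are uniform.

Write $Z_0=(x,y)$ in its chart, and put $\xi=[x]$ and $\zeta=[y]$ in $\PP(T)$. Let $\|v\|_t$ be the norm of $v$ transported to $g_tZ_0$. Define the Bowen sets
$$
B_n^+=\{v\in\RR y+T_0;\ e^t\|v\|_t\le1\},\qquad
B_n^-=\{v\in\RR x+T_0;\ e^t\|v\|_{-t}\le1\}.
$$
We regard them as neighborhoods of $\xi$ and $\zeta$, through $v\mapsto[x+v]$ and $v\mapsto[y+v]$. They contain a ball of radius $e^{-2t}$. By \eqref{forni}, they have diameter at most $Ce^{-ct}$.

Samples with the same word $\cQ_0^n$ have nearby orbits up to time $t$, so their points $\xi$ differ by an element of $CB_n^+$. The same holds for $\cQ_{-n}^0$, $\zeta$ and $B_n^-$. In particular $\xi$ is $\cF$-measurable. Let a subscript $n$ denote the cell containing a variable in a grid of mesh $2^{-n}$. The mutual information of $\cQ_{-n}^0$ and $\cF$ is $o(n)$, by stationarity. Therefore
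\begin{equation}\label{indep}
I(\zeta_n;\cF)=o(t).
\end{equation}

We also use the usual volume count.

\begin{lem}\label{count}
Fix a future, a subspace $W\subset T$ and a set $A\subset\PP(W)$. Consider the samples in $\Gamma$ with this future such that $y\in W$ and the slice $W\cap B_n^-$ is contained in $A$ and has volume at least $v$. They have at most $e^{o(t)}\mathrm{vol}(A)/v$ different words $\cQ_{-n}^0$.
\end{lem}

\begin{proof}
Fix a small $\rho$. The future determines $x$ up to a bounded scalar, so we may divide the samples into $O(1/\rho)$ groups in which $x$ is known up to $\rho$. Two samples of a group whose slices, scaled by $\rho$, intersect have orbits $C\rho$-close on $[-t,0]$. The words of such samples can differ only when the orbit is $C\rho$-close to the boundary of $\cQ$. The frequency of these times tends to $0$ with $\rho$. Now take a maximal family of disjoint scaled slices.
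\end{proof}

\subsection{An adapted subspace}

Let $S\subset T$ be the smallest subspace containing $y$ almost surely, conditionally on $\cF$. At time $1$ we condition on less, so the transport of $S$ is contained in $S\circ f$. By stationarity they are equal.

Identify the fibers over $Y_0$ and $Z_0$ by transport. Let $V$ be the smallest subspace containing $\Pi$ and $S$ almost surely, conditionally on $\cG_0$. At time $1$ we now condition on more, and the same argument shows that $V$ is adapted. Let $m$ be its dimension and $\Lambda$ its growth. Since $\Pi$ has growth zero,
\begin{equation}\label{volumes}
\mathrm{vol}(V\cap B_n^\pm)=e^{-(m\pm\Lambda)t+o(t)}.
\end{equation}

\begin{prop}\label{entropy}
We have $m+\Lambda-2m\eta\le h\le m-\Lambda$.
\end{prop}

\begin{proof}
The slice $S\cap B_n^-$ is a central section of the bounded symmetric convex body $V\cap B_n^-$. Its volume is thus at least $e^{-(m-\Lambda)t-o(t)}$. Lemma \ref{count} with $W=S$ gives the upper bound. We prove the lower bound in three steps.

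\smallskip
\emph{Step 1: a coupling.} Put $q=m-2$. Draw samples $\omega_0,\dots,\omega_q$ which are conditionally independent given a common $\cG_0$. For $i\ge1$, draw $\omega_i'$ from the conditional law given the future of $\omega_i$, independently of everything else. Put $\omega_0'=\omega_0$.

Let $\xi^i$ and $\zeta^i=[y^i]$ be the two points associated to $\omega_i'$, and let $\ell^i$ be the line joining them. We view all of them in the chart of $\omega_0$. This involves changes of chart from a finite list. Since $\xi^i$ is also the point associated to $\omega_i$, all the $\xi^i$ lie on the line $\ell^0=\PP(\Pi)$.

By the definition of $V$, the vectors $x,y^0,\dots,y^q$ form a basis of $V$ with positive probability. Fix an event $\cE$ of positive probability on which this basis is uniformly non-degenerate, the changes of chart are constant, and all the samples lie in $\Gamma$. Let $H$ denote entropy conditional on $\cE$.

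\smallskip
\emph{Step 2: entropy along each line.} The $\sigma$-algebra $\cG_0$ of $\omega_i'$ determines $\ell^i$ and $\zeta^i$. Given it, $\xi^i_n$ determines $n$ digits, up to bounded ambiguity. Hence
$$H(\xi_n^i\mid\ell_n^i,\zeta_n^i)\ge2(1-\eta)t-o(t).$$

For $j\ge1$, the point $\zeta^j$ is independent of the other samples given the future of $\omega_j$. For $i\ge1$, the point $\zeta^0$ is independent of $\omega_i'$ given the future of $\omega_i$. By \eqref{indep} and the chain rule, the mutual information of $\omega_i'$ and $(\zeta_n^j)_{j\ne i}$ is therefore $o(t)$. This remains true conditionally on $\cE$. Thus, for $0\le i\le q$,
\begin{equation}\label{lines}
H(\xi_n^i\mid\ell_n^i,\zeta_n^0,\dots,\zeta_n^q)\ge2(1-\eta)t-o(t).
\end{equation}

\smallskip
\emph{Step 3: adding the directions.} Fix a Euclidean norm in the chart, and normalize the $y^j$. Let $v\in V$ be a unit vector orthogonal to $y^0,\dots,y^q$, and put $\cZ=(v,y^0,\dots,y^q)_n$. We can write
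$$\xi^i=[\,v+c_0^iy^0+c_1y^1+\dots+c_qy^q\,].$$
Here $c_1,\dots,c_q$ do not depend on $i$, because the $\xi^i$ lie on one line through $\zeta^0$. Put $c_0=c_0^0$.

The vector $v$, and all the coordinates of $\xi^i$ except the $i$-th, are Lipschitz functions of $\ell^i,\zeta^0,\dots,\zeta^q$. So \eqref{lines} shows that $(c_i)_n$ has entropy at least $2(1-\eta)t-o(t)$, given $\cZ$ and the $(c_j)_n$ with $j\ge1$ and $j\ne i$. The chain rule, with $c_0$ taken last, gives
$$H(\xi_n^0\mid\cZ)\ge2(m-1)(1-\eta)t-o(t).$$

Given $\cZ$ and the word $\cQ_0^n$ of $\omega_0$, the point $\xi^0$ lies within $Ce^{-2t}$ of a single slice $V\cap CB_n^+$. By \eqref{volumes}, it lies in one of at most $e^{2(m-1)t-(m+\Lambda)t+o(t)}$ cells. Since $H(\cQ_0^n)\le ht+o(t)$, the lower bound follows.
\end{proof}

Proposition \ref{entropy} gives $\Lambda\le m\eta$. The space $R':=V\cap R$ is constant by ergodicity, and $\Lambda$ is also the growth of $p(V\cap T_0)$. By Lemma \ref{growth}(1), this last space is $0$ or $p(T_0)$.

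Suppose that the rank is at least two, that $p(V)=p(T)$, and that $R'\ne R$. A non-zero functional on $R$ vanishing on $R'$ extends uniquely to a functional vanishing on $V$. This gives an equivariant section of $T_0^*$, contrary to Lemma \ref{growth}(2). So there are only two possibilities:
$$V=T,\qquad\text{or}\qquad V=\Pi\oplus R'\ne T.$$
In both, $\Lambda=0$ and $h\ge m-2m\eta$. In \S\ref{algebraic} and \S\ref{arith} we assume the second possibility and reach a contradiction.

\subsection{The subspace is algebraic}\label{algebraic}

The set $V\cap B_n^-$ is now comparable to a box with one side $e^{-2t}$ and $m-2$ sides $e^{-t}$. Its sections by proper subspaces have volume at least $ce^{-(m-1)t}$. Since $h>m-1/3$, Lemma \ref{count} forces $S=V$. So $V$ is $\cF$-measurable.

Apply the same lemma to the $Ce^{-t}$-neighborhood of a hyperplane of $V$. We obtain, for every hyperplane $W$ of $V$ and every $\rho>0$,
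\begin{equation}\label{frostman}
\Prob\big(\Gamma\cap\{\dist(\zeta,\PP W)\le\rho\}\mid\cF\big)\le C\rho^{1/2}.
\end{equation}
Put $\Gamma'=\Gamma\cap\{\Prob(\Gamma\mid\cF)\ge1/2\}$.

\begin{lem}\label{cover}
The values of $V$ on $\Gamma'$ are covered by $\rho^{-o(1)}$ balls of radius $\rho$.
\end{lem}

\begin{proof}
Take $N\le e^{ct/5}$ futures of samples of $\Gamma'$, in the same chart, whose spaces $V_1,\dots,V_N$ are $e^{-ct/2}$-separated. Let $A_i$ be the set of words $\cQ_{-n}^0$ of the samples of $\Gamma$ with the $i$-th future.

If such a sample has its word in $A_j$ with $j\ne i$, then $\zeta$ is within $Ce^{-ct}$ of $\PP(V_j)$. It is therefore within $Ce^{-ct/2}$ of a hyperplane of $V_i$. By \eqref{frostman}, this has conditional probability at most $Ce^{-ct/4}$. So the words belonging only to $A_i$ carry conditional probability at least $1/4$ on $\Gamma$, and there are at least $e^{ht-o(t)}$ of them. Samples of $\Gamma$ have at most $e^{ht+o(t)}$ words in all. Hence $N\le e^{o(t)}$.
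\end{proof}

\begin{lem}\label{alg}
Almost surely, $V$ is defined over $\overline\QQ$. It is preserved by an integer matrix $\gamma$ which preserves $T$, is trivial on $R$, is symplectic on $p(T)$, and has on $T$ a simple dominant eigenvalue with eigenvector in $V$.
\end{lem}

\begin{proof}
Fix a large $M$. Divide $\Gamma'\cap f^n\Gamma'$ into classes, according to the pieces of $\cQ$ and the cells of mesh $e^{-Mt}$ containing $V$, at the times $-n$ and $0$. By Lemma \ref{cover} there are $e^{o(t)}$ classes. By the Borel--Cantelli lemma, for almost every $\omega_1\in\Gamma'$ and every large $n$ with $f^{-n}\omega_1\in\Gamma'$, the class of $\omega_1$ has probability at least $e^{-ct/30}$.

For a sample $\omega_i$ of this class, write $Z_{-n}=(x_i^-,y_i^-)$ and $Z_0=(x_i,y_i)$. We can choose $\omega_2$ in the class such that
$$|\langle x_1^-,x_2^-\rangle|\ge e^{-ct/10}\qquad\text{and}\qquad|\langle y_1,y_2\rangle|\ge e^{-ct/10}.$$
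Indeed, given $\cG_{-n}$, failure of the first inequality confines $s_{-n}$ to an interval of length $Ce^{-ct/10}$. On $f^n\Gamma$ this has probability at most $Ce^{-ct/20}$, since the dimension exceeds $1/2$. The same bound holds for the second inequality, by \eqref{frostman}.

Let $A_i$ be the transport along $\omega_i$ from time $-n$ to time $0$. It is an integer matrix of norm $O(e^t)$. Put $\gamma=A_1A_2^{-1}$. By \eqref{forni}, for $v\in T$,
$$\gamma v=e^{2t}\langle x_1^-,x_2^-\rangle\langle v,y_2\rangle\,y_1+O(e^{(2-c)t}\|v\|).$$
So $\gamma$ maps the ball of radius $e^{-ct/5}$ around $[y_1]$ into a much smaller concentric ball, with Lipschitz constant at most $1/2$. The fixed point is the eigendirection of a simple dominant eigenvalue. It is algebraic, of bounded degree and of height $e^{O(t)}$.

The two samples are in the same class, so $\dist(\gamma V,V)\le Ce^{(4-M)t}$, where $V=V(\omega_1)$. Iterating $\gamma$ from $[y_1]\in\PP(V)$ shows that the fixed point is within $Ce^{(4-M)t}$ of $\PP(V)$.

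By \eqref{frostman}, we can choose $m$ such samples with the same future, whose points $\zeta$ span $V$. For every large $N$, each of them has an admissible $n$ in $[N,2N]$. The span $V^{(N)}$ of the corresponding fixed points is algebraic, of bounded degree and of height $e^{O(N)}$. It lies within $Ce^{(4-M)N\tau}$ of $V$.

By Liouville's inequality, two distinct subspaces of such degree and height are at distance at least $e^{-CN}$, where $C$ does not depend on $M$. For large $M$ we conclude that $V^{(N)}=V^{(N+1)}$ eventually, so that $V=V^{(N)}$. The same inequality gives $\gamma V=V$. This proves the lemma on a set of positive probability, hence almost surely by ergodicity.
\end{proof}

\subsection{Galois conjugates}\label{arith}

Transport is given by integer matrices, so every conjugate $V^\iota$ is adapted. The plane $p(V)^\iota$ is symplectic, so it has growth zero. We distinguish three cases.

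\smallskip
\emph{Case 1: $\mathbf k\ne\QQ$.} Take a proper conjugate. If the rank is at least two, $p(V)^\iota$ contradicts Lemma \ref{growth}(1). If the rank is one, $V^\iota$ is a proper subspace of $T^\iota$ projecting onto $p(T^\iota)$. As before, we get an equivariant covector vanishing on it, contrary to Lemma \ref{growth}(2).

\smallskip
\emph{Case 2: $\mathbf k=\QQ$ and the rank is at least two.} By Lemma \ref{alg}, $p(V)$ is an eigenspace of the rational operator $\gamma+\gamma^{-1}$ on $p(T)$. Let $\theta$ be the eigenvalue. This operator is self-adjoint for the symplectic form. So $\iota\theta\ne\theta$ implies $p(V)^\iota\subset p(T_0)\otimes\CC$. For a given $\iota$, this inclusion holds almost surely as soon as it has positive probability. If the rank is at least three, Lemma \ref{growth}(1) then shows that $\theta$ is rational.

Let $\pi_Y$ be the symplectic projection of $p(T)$ onto $p(\Pi)$ at $Y$. If $\theta$ is rational, then $\pi_{Y_0}$ is rational. If it is not, then the rank is two and $\gamma+\gamma^{-1}$ is scalar on $p(T_0)$. In both cases there are real algebraic numbers $a\ne a'$ such that $a\pi_Y+a'(1-\pi_Y)$ preserves the integer lattice of $p(T)$ at $Y=Y_0$.

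The set of $Y\in\cM$ with this property is closed and $G$-invariant. It is null, because $\pi_Y$ takes countably many values on it in each chart. So $Y_0$ lies in a sub-locus, a contradiction.

\smallskip
\emph{Case 3: $\mathbf k=\QQ$ and the rank is one.} The annihilator of $V^\iota$ is spanned by equivariant covectors $\ell$. For these, $\ell(x(Z_k))=e^{k\tau}\ell(x(Z_0))$, and similarly for $y$ with $e^{-k\tau}$. Stationarity forces $\ell(x)=\ell(y)=0$.

Hence $\Pi$ lies in $\bigcap_\iota V^\iota$, which is a proper rational subspace. So some non-zero integer covector on $T$ vanishes on $\Pi$. Let $\ell_0\ne0$ be its restriction to $R$. Consider the set of $Y$ at which the extension of $\ell_0$ vanishing on $\Pi$ is integral. It is closed, $G$-invariant and null, and it contains $Y_0$. This is again a contradiction.

\subsection{End of the proof of Theorem \ref{rigidity}}

We now know that $V=T$. So $h\ge m-2m\eta$, with $m=\dim T$. Suppose that $\Prob(Z_0\in B)>3/4$ and $\mu(\Theta B)<\beta$. The second inequality persists for a compact neighborhood $B'$ of $B$.

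Fix $\epsilon>0$ and then a small $\rho$. Samples of $\Gamma$ have at least $e^{ht-o(t)}$ words $\cQ_0^n$. As in Lemma \ref{count}, we can therefore find $e^{(h-\epsilon)t}$ of them whose orbits are $3\rho$-separated on $[0,t]$. Each of these orbits is in $B$ at more than half of the times $k\tau\le t$.

The set of surfaces which stay $\rho$-close to one of these orbits has $\mu$-measure at least $e^{-mt-o(t)}$. Indeed, we may perturb $x$ by a small multiple of $B_n^+$, and the remaining coordinates by a small constant. These sets are disjoint, and their points visit $B'$ at more than half of the times. Lemma \ref{gap}(2) gives $h-\epsilon-m\le-\kappa$. This is impossible if $2m\eta<\kappa$ and $\epsilon$ is small. \qed

\section{Hall's ray and the dimension of level sets}\label{sechall}

For $r>0$, define
\begin{equation}\label{defD}
D(r):=\sup\{\text{dimensions of ergodic generic chains of level at least }r\}.
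\end{equation}
We prove Theorem \ref{main} with $D_\cM(L)=D(\sqrt{2/L})$.

\subsection{Blocks}

Fix a small $\eta<\min(\eta_1/2,\eta_3)$. By Smillie and Weiss \cite{sw}, $\cM$ contains a horizontally periodic surface $X^*$, and its horocycle orbit is relatively compact.

Choose a compact set $K$ containing this horocycle orbit and a neighborhood of a large sublevel set of $F_\emptyset$. By Lemma \ref{tight}, we may assume that $\Prob(Z_0\in K)>0.9$ for every generic chain of dimension at least $1-\eta$. By \eqref{drift}, we may also assume the following.
\begin{itemize}
\item Every surface in a given compact set has a descendant of bounded depth in the interior of $K$.
\item For $n_0$ large and $Y\in K$, at least two thirds of the intervals of depth $n_0$ end in the interior of $K$.
\end{itemize}
We call these last intervals \emph{plain blocks}. We fix $n_0$ such that $\frac23\ge2^{-\eta n_0/2}$ and $\epsilon_{n_0}\le1/3$ in Lemma \ref{gap}.

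Choose plain blocks successively and uniformly, starting from a generic surface of $K$, and mark the times between blocks. Corollary \ref{extract} gives $D(r)\ge1-\eta/2$ for small $r$. Repeating this with larger values of $n_0$ shows that $D(r)\to1$ as $r\to0$.

From now on $r$ is small. A geodesic segment is \emph{thick} if its systole is bounded below by a constant depending only on the choices made so far, and not on $r$. Segments corresponding to plain blocks are thick.

A \emph{good block} for $Y\in K$ is a dyadic interval $J$, of depth $n\ge1$, such that $Y_J$ is in the interior of $K$ and
$$\sys(g_tu_sY)>r\qquad\text{for all }s\in J,\ 0\le t\le n\tau.$$
For a given $J$, this is an open condition on $Y$. Good blocks can be concatenated.

\begin{lem}\label{connect}
After decreasing $\beta$, the following holds. Let $B\subset K$ be compact with $\mu(\Theta B)>0$. Let $B^+$ be the set of ends of concatenations of plain blocks starting in $B$.
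\begin{enumerate}
\item We have $\mu(\Theta B^+)\ge\beta$.
\item If $\mu(\Theta\cT)\ge\beta$, there are $Y\in B$, $s\in(0,1)$, $t_0\ge0$, $Z\in\cT$ and $|a|\le1$ such that $g_{t_0}u_sY=\bar u_aZ$, and the segment $g_tu_sY$, $0\le t\le t_0$, is thick.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a Borel map $\phi:\Theta B\to B$ with $Y\in\Theta\phi(Y)$. Pushing forward the normalized restriction of $\mu$ gives a probability measure $\nu$ on $B$ with $\|\nu\|<\infty$. One uniformly chosen plain block transforms $\nu$ into $\nu'\le\frac32\nu\cP^{n_0}$, so $\|\nu'\|\le\frac12\|\nu\|+\frac32C_0$. After many blocks the norm is at most $4C_0$. Now \eqref{cs} gives (1).

By Lemma \ref{gap}(3), for a fixed $t_1$ the set $g_{t_1}\Theta^2u_{1/2}B^+$ meets $\Theta^2\cT$. Since $\Theta$ is small, every element of $\Theta^2g_{t_1}\Theta^2u_{1/2}$ has the form $\bar u_{-a}g_{t'}u_{s'}$, with $|a|\le1$, $|t'-t_1|\le1$ and $s'\in(0,1)$. This gives (2).
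\end{proof}

\subsection{Excursions of prescribed depth}

For $\delta>0$, a \emph{$\delta$-excursion} is a good block $J$ such that, for every $s\in J$, the minimum of the systole along the corresponding segment is less than $r+\delta$. Let $\cB_\delta\subset K$ be the compact set of surfaces having no $\delta$-excursion.

\begin{prop}\label{excursion}
If $r$ is small enough, then $\mu(\Theta\cB_\delta)=0$ for all $\delta>0$.
\end{prop}

\begin{proof}
We may assume $\delta\le r$. Fix $\rho\in(r,r+\delta)$. Let $p_0$ be the length of the shortest horizontal saddle connection of $X^*$, and $q_0$ the smallest height of a horizontal cylinder. Put $A=2p_0^2/\rho^2$.

Any two surfaces of $K$ have a plain block in common. So there is $s\in[0,1]$ such that the forward rays of $u_sX^*$ and $u_{s+A}X^*$ are both thick, say with systole at least $r_0$. Consider the geodesic through
$$W=A^{-1/2}\begin{pmatrix}1&-s-A\\1&-s\end{pmatrix}X^*.$$
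Along it, a saddle connection $(p,q)$ of $X^*$ has minimal squared length
$$\frac2A\,|p-sq|\,|p-(s+A)q|.$$
For horizontal saddle connections, the least value is $\rho^2$.

Suppose $q\ne0$. One of the two factors is at least $A|q|/2$. Call the other one $e$. If $e\le|q|$, then $2e|q|$ is the minimal squared length on one of the two thick rays, so $2e|q|\ge r_0^2$. Otherwise $e|q|\ge q_0^2$. Thus the minimal systole along the geodesic is exactly $\rho$, and the geodesic is thick outside a bounded interval of time.

Take a segment of this geodesic with very long thick parts at both ends. Let $Y^*$ be its initial point. Choose a dyadic interval following this segment, and extend it by bounded depth so that it ends in the interior of $K$. For all $Y$ near $Y^*$ and all parameters in this interval, the minimal systole is still in a fixed compact subinterval of $(r,r+\delta)$. The corresponding ends contain a compact set $B\subset K$ with non-empty interior.

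Let $\cT$ be the image of $B^+$ under the rotation by $\pi/2$, which reverses geodesics. Then $\mu(\Theta\cT)\ge\beta$. Each forward ray from $\cT$ starts with a long thick part, makes an excursion of the above depth, and continues with another long thick part.

If $\mu(\Theta\cB_\delta)>0$, apply Lemma \ref{connect}(2) to $\cB_\delta$ and $\cT$. We have $g_t\bar u_a=\bar u_{e^{-2t}a}g_t$, so the factor $\bar u_a$ is negligible after the first thick part. Take the dyadic interval containing the resulting parameter, of the depth reached at the end of the second thick part. Varying the parameter in this interval is negligible during the excursion. After an extension of bounded depth, we get a $\delta$-excursion for a surface of $\cB_\delta$. This is a contradiction.
\end{proof}

\subsection{Large families of good blocks}

We first show that a chain keeps a margin from its level. This will allow us to follow it from a slightly different starting point.

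\begin{lem}\label{margin}
Let $\eta$ and $r$ be small enough. For a generic chain of level at least $r$ and dimension at least $1-\eta$, with probability at least $0.8$ we have
\begin{equation}\label{slack}
Z_0\in K\qquad\text{and}\qquad\sys(g_tZ_0)\ge r(1+e^{-|t|})\quad\text{for all }t\in\RR.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $Z_0\in K$ and that the inequality fails at time $t$. Then $|t|\ge\log(c/r)$. Some saddle connection has minimal length between $r$ and $r(1+e^{-|t|})$, attained at a time $t'$ with $|t-t'|\le2$. Put $k=\lfloor t'/\tau\rfloor$.

On $Y_k$ this saddle connection has holonomy $(p,q)$, with $|q|$ comparable to $r$. For all saddle connections with $|q|$ in this range, the intervals $\{s;\ 2|q||p-sq|<r^2\}$ have length comparable to $1$. So their union has boundedly many boundary points near $[0,1]$. The number $s_k$ is outside this union and within $C2^{-|k|/2}$ of it. It therefore lies in one of boundedly many dyadic intervals of depth $\ell=\lfloor|k|/2\rfloor$, determined by $Y_k$.

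By Pinsker's inequality, $\mathbb E|1+\log_2\sigma_0(j_0)|\le C\sqrt\eta$. By the maximal ergodic theorem, outside an event of probability $C\eta^{1/4}$,
$$\sum_{|i|\le N}|1+\log_2\sigma_i(j_i)|\le\eta^{1/4}N\qquad\text{for all }N\ge1.$$
When this holds, the interval of depth $\ell$ containing $s_k$ has $\sigma_k$-measure at most $2^{-\ell/2}$. So the remaining probability of failure at $k$ is at most $C2^{-|k|/4}$. The sum over the relevant $k$ tends to $0$ with $r$.
\end{proof}

Fix $d$ with $1-\eta<d<D(r)$. Choose an ergodic generic chain of level at least $r$ and dimension greater than some $d'>d$. Choose an event $\Gamma$ of probability greater than $3/4$ on which
\begin{itemize}
\item \eqref{slack} holds;
\item $\sigma_0(J_n)\le C2^{-d'n}$ for all $n$;
\item $Z_0$ lies in a compact set $K_1$ of generic surfaces.
\end{itemize}
Let $K_2=\Theta'K_1$, where $\Theta'$ is a sufficiently large compact subset of $G$. This is again a compact set of generic surfaces.

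A \emph{family} for $Y\in K$ is a set of at least $2^{dn}$ good blocks of the same depth $n$, all ending at distance less than $1/n$ from $K_2$. It has \emph{order} $N$ if $n\le N$ and the systole exceeds $r+1/N$ along its blocks. Let $O_N$ be the set of $Y\in K$ having a family of order $N$. These sets are open in $K$ and increasing. Put $\cB=K\setminus\bigcup_NO_N$.

\begin{prop}\label{family}
If $r$ is small enough, then $\mu(\Theta\cB)=0$.
\end{prop}

\begin{proof}
Almost every $\omega\in\Gamma$ has the following two properties, conditionally on $\cG_0$. Every neighborhood of $s_0$ meets $\Gamma$ with positive probability. Almost every continuation returns to $\Gamma$ with positive frequency. Let $\cT$ be a compact set of points $Z_0(\omega)$ of such samples, with probability greater than $3/4$. By Theorem \ref{rigidity}, $\mu(\Theta\cT)\ge\beta$.

Suppose that $\mu(\Theta\cB)>0$. Lemma \ref{connect} gives $Y\in\cB$ and $g_{t_0}u_sY=\bar u_aZ$, with $Z\in\cT$. There is a local diffeomorphism $b\mapsto s(b)$ near $b=0$, with $s(0)=s$, such that
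$$g_{t_0+O(1)}u_{s(b)}Y=\bar u_{O(1)}u_bZ.$$
The points $u_bZ$ include the points $Z_0$ of nearby samples with the same $\cG_0$.

For infinitely many $n$, the nearby samples lying in $\Gamma\cap f^{-n}\Gamma$ have conditional probability bounded below. Their parameters $s(b)$ thus meet at least $c2^{d'n}$ dyadic intervals of depth $n+\lceil t_0/\tau\rceil$.

Take any parameter in one of these intervals. Its geodesic is thick up to time $t_0$. After a bounded shift of time, it then follows the geodesic $g_tZ_0$ of the sample, for $0\le t\le n\tau$. The error is an element of $G$ within $Ce^{-2t_*}$ of the identity, where $t_*=\min(t,n\tau-t)$.

Apply \eqref{slack} at both ends of the segment. The systole of $g_tZ_0$ is at least $r(1+e^{-t_*})$, which absorbs the error when $t_*$ exceeds a fixed constant. For smaller $t_*$ the geodesic is thick. So the systole exceeds $r$ throughout.

Extend each interval by bounded depth so that it ends in the interior of $K$. These ends lie in $K_2$. A fixed proportion of the extended intervals have the same depth. For large $n$ they form a family for $Y$, a contradiction.
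\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
For $r$ small, $X$ generic and $I$ a non-empty open interval,
$$\dim_H\Big\{s\in I;\ \liminf_{t\to+\infty}\sys(g_tu_sX)=r\Big\}\ge D(r).$$
Moreover $D(r)=\sup_{r'>r}D(r')$.
\end{prop}

\begin{proof}
After a translation of the parameter, we pass to a descendant and assume that $X\in K$ and $I=[0,1]$. Keep $d$ as above. For each large $N$, define a measure $\sigma^N$ on paths by choosing blocks successively. Suppose that a block has ended at time $n$, and that $i-1$ insertions have been made. Use the first of the following rules that applies.
\begin{enumerate}
\item If $n\ge2^i$ and $Y_n$ has a $(1/i)$-excursion of depth at most $\sqrt n$, follow one. This is the $i$-th \emph{insertion}.
\item If $Y_n\in O_N$, choose a block uniformly in a family of order $N$.
\item Choose a plain block uniformly.
\end{enumerate}
The systole exceeds $r$ along every path. Insertions occupy $O(\sqrt n\log n)$ of the first $n$ times. Any other block, of depth $\ell$, has conditional probability at most $2^{-(1-\eta)\ell}$.

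\smallskip
\emph{Step 1: times between blocks are regular.} Fix a sub-locus $\cN$. It is disjoint from $K_2$. So blocks from rule (2) of depth greater than some $\ell_\cN$ end at distance at least some $\rho_0$ from $\cN$. Given a time $n$ between blocks, let $n'$ be the end of the last such block, or $0$ if there is none.

Between $n'$ and $n$, all blocks other than insertions have depth at most $\max(\ell_\cN,n_0)$. Since $\eta<\eta_1$, the time $n$ is regular, with constants independent of $N$, unless it comes within $O(\sqrt n\log n)$ after an insertion. These exceptions have density zero. So hypotheses (2) and (3) of Corollary \ref{extract} hold, with exponent $1-\eta$, whenever we mark only times between blocks.

\smallskip
\emph{Step 2: there are infinitely many insertions.} Fix $N$. Suppose that, with positive probability, the $i$-th insertion never occurs. On these paths mark all times between blocks. They have positive density. Every limit point of the surfaces at marked times is in $\cB_{1/i}$, since having a given excursion is an open condition.

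Corollary \ref{extract} gives a bounded ergodic generic chain of dimension at least $1-\eta$ with $\Prob(Y_0\in\cB_{1/i})>0$. This contradicts Theorem \ref{rigidity} and Proposition \ref{excursion}. Hence $\liminf\sys(g_tu_sX)=r$ for $\sigma^N$-almost every $s$.

\smallskip
\emph{Step 3: rule (3) is rarely used.} Fix $\theta>0$ and mark the times at which rule (3) is used. We claim that for some $N$ they almost surely have upper density less than $\theta$.

Otherwise, apply Corollary \ref{extract} to the sequence $\sigma^N$. At marked times the surface lies in $K\setminus O_N$, and these compact sets decrease to $\cB$. We get a bounded ergodic generic chain of dimension at least $1-\eta$ with $\Prob(Y_0\in\cB)>0$. This contradicts Theorem \ref{rigidity} and Proposition \ref{family}.

\smallskip
For this $N$, almost surely
$$\liminf_{n\to\infty}-\frac1n\log_2\sigma^N(J_n)\ge d(1-n_0\theta).$$
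The mass distribution principle gives the first assertion, on letting $\theta\to0$ and $d\to D(r)$.

Finally, take a limit of empirical distributions for this $\sigma^N$. Insertions have density zero, so this chain has level at least $r+1/N$. Its dimension is at least $d(1-n_0\theta)$. It is generic by Step 1 and Lemma \ref{repel}, because its blocks have bounded depth. Passing to an ergodic component gives $D(r+1/N)\ge d(1-n_0\theta)$. This proves the second assertion.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{upper}
Let $X$ be generic, let $r$ be small and let $r_i\nearrow r$. Put
$$E_i=\{s\in[0,1];\ \sys(g_tu_sX)\ge r_i\text{ for all large }t\}.$$
Then $\inf_i\dim_HE_i\le D(r)$.
\end{prop}

\begin{proof}
Suppose that $\dim_HE_i>d'>d>1-\eta$ for all $i$. By Frostman's lemma, $E_i$ carries a probability measure $\sigma^i$ with $\sigma^i(J)\le C_i|J|^{d'}$. Set
$$S_n=-\log_2\sigma^i(J_n)-dn\ge(d'-d)n-O(1).$$
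Mark the times $n$ such that $S_n\ge S_k$ for all $k\le n$. They are regular and satisfy hypothesis (3) of Corollary \ref{extract}.

The increments of $S_n$ have uniformly bounded conditional fourth moments. So the averages of their squares are almost surely eventually bounded by an absolute constant. The maximum of $S_n$ grows only at marked times, and by at most the corresponding increment. By the Cauchy--Schwarz inequality, marked times have lower density at least $c(d'-d)^2$, with $c$ absolute.

Corollary \ref{extract} gives an ergodic generic chain of dimension at least $d$. Its level is at least $r$, since $r_i\to r$. So $d\le D(r)$. As $D(r)>1-\eta$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=\sqrt{2/L}$, with $L$ large. The set $\{s\in[0,1];\ L_X(s)\le L\}$ is contained in each $E_i$, if we take $r_i<r$. Proposition \ref{upper}, applied to the surfaces $u_kX$ for $k\in\ZZ$, gives $\dim_H\{L_X\le L\}\le D(r)$. Proposition \ref{lower} gives $\dim_H\{\alpha\in I;\ L_X(\alpha)=L\}\ge D(r)$. This proves the two equalities.

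The function $D$ is non-increasing and tends to $1$ as $r\to0$. It is continuous from the right by Proposition \ref{lower}. Finally, if $r'<r$ and $r_i<r'$, that proposition gives $D(r')\le\dim_HE_i$. By Proposition \ref{upper}, $\lim_{r'\nearrow r}D(r')\le D(r)$. So $D$ is also continuous from the left.
\end{proof}

\end{document}
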